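# Deterministic Fully Dynamic Maximal Matching in Subpolynomial Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that maintains a maximal matching of a general $n$-vertex graph under edge insertions and deletions in $n^{o(1)}$ amortized time per update. The best previous bound was $n^{1/2+o(1)}$, even for randomized algorithms against an adaptive adversary.

## 1. Introduction

A matching is *maximal* if every edge has a matched endpoint. Against an oblivious adversary, randomized algorithms maintain one in $O(\log n)$ amortized update time [BGS11], and even in $O(1)$ [Sol16]. For deterministic algorithms, and for randomized algorithms against an adaptive adversary, all known bounds are polynomial:

| Authors | Update time |
|---|---|
| Ivković and Lloyd [IL93] | $O((n+m)^{1/\sqrt2})$ |
| Neiman and Solomon [NS13] | $O(\sqrt m)$ |
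| Bernstein, Bhattacharya, Kiss and Saranurak [BBKS25] | $\tilde O(n^{8/9})$; randomized $\tilde O(n^{3/4})$ |
| Chuzhoy, Khanna and Song [CKS26] | $n^{1/2+o(1)}$ |

We remove the polynomial gap between the two settings.

**Theorem.** *There is a deterministic algorithm that explicitly maintains a maximal matching of an initially empty $n$-vertex graph, under edge insertions and deletions, in $n^{o(1)}$ amortized time per update.*

The matched vertices form a vertex cover of at most twice the optimum size. So the theorem also gives a deterministic dynamic $2$-approximation for vertex cover in subpolynomial time. Earlier deterministic algorithms of this speed achieve $2+\epsilon$.

### Approach

We start from the dynamic primal-dual method of Bhattacharya, Henzinger and Italiano [BHI]. They raise edge weights until every edge has a nearly tight endpoint. They maintain this state through lazily updated vertex levels and a potential function. They then round the weights by sampling.

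We use the same three steps, but we sample *vertices*. The weights split almost all tight vertices into expanders, called *cores*. A core keeps a perfect matching under many deletions, even while it lends out some of its vertices.

Maximality also requires handling the edges among the remaining vertices. We arrange that nearly every such edge is of one of three kinds.

- It lies in a subgraph of small degree.
- One endpoint is a *hub*: it has so many lightly used neighbors that it can always take one.
- Both endpoints are *guests* of the same core, on opposite sides. A core can absorb any such pair, adjacent or not, so we never need to inspect these edges.

The remaining $1/K$ fraction of the edges is handled recursively, for some $K=n^{o(1)}$.

We borrow several other ideas. Lemma 1 is related to local flow balancing [AL93] and, in its first application, to edge-degree constrained subgraphs [BS15]. Cores play the role of absorbers in extremal graph theory [RRS06]. We certify expansion by the cut-matching game [KRV09], allowing a few imaginary edges as in [CGLNPS20]. Giving high-degree vertices priority in rematching appears in [BBKS25, CKS26].

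## 2. Conventions and cited tools

A quantity is *small* if it is at most $n^{o(1)}$. We assume that $n$ is large. For edge weights $y$, we write $y(\partial U)$ for the weight leaving $U$ and $\deg_y(U)$ for the sum of weighted degrees in $U$. Real numbers are stored with $O(\log n)$ bits; the slack in our estimates absorbs the inverse-polynomial errors.

Fix a small $\gamma\ge 2^{\log^{2/3}n}$, large enough that F1–F3 hold on inputs of size $\mathrm{poly}(n)$, with running time at most $\gamma$ times the input size. All five tools are deterministic.

**F1 (expander decomposition [LS21]).** Given a graph and vertex weights $\mu(v)\in[1,2n]$, one can partition the vertices so that at most $\mu(V)/\log^3n$ edges join different parts, and every part $P$ satisfies
$$e(U,P\setminus U)\ge \min\{\mu(U),\mu(P\setminus U)\}/\gamma\qquad\text{for all }U\subseteq P.$$

**F2 (cut player [KKOV07, CGLNPS20]).** On a set $X$, the cut player plays $\rho=O(\log n)$ rounds. In each round it names two disjoint subsets of equal size and receives an arbitrary perfect matching between them. At the end, every $U\subseteq X$ is left by at least $\min\{|U|,|X\setminus U|\}/\gamma$ matching edges.

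We play this game on $Q$ copies of each vertex in some set. A round then prescribes integer net supplies in $[-Q,Q]$ with sum zero. We answer with the paths of an integral flow meeting these supplies, after matching opposite copies of the same vertex to each other. A cut with at least $u$ of the vertices on each side is then crossed by at least $Qu/\gamma$ of the paths.

**F3 (maximum flow [BCK+23]).** One can compute an exact integral maximum flow for polynomially bounded integer capacities.

**F4 (rounding by pessimistic estimators [Rag88]).** Given $p\in[0,1]^V$ and polynomially many vectors $\alpha$, one can find $X\in\{0,1\}^V$ such that every $\alpha$ satisfies
$$\Big|\sum_v\alpha_v(X_v-p_v)\Big|=O\big(\|\alpha\|_\infty\sqrt{|\mathrm{supp}\,\alpha|\log n}\big).$$
The time is near-linear in $|V|$ plus the number of nonzero entries.

**F5 (directed expander pruning and short-path oracle [BPS20]).** Consider an $N$-node digraph with maximum degree $N^{o(1)}$ and directed conductance $N^{-o(1)}$, undergoing arc deletions. In total time $N^{1+o(1)}$, one can maintain a shrinking node set $X$ that misses at most $tN^{o(1)}$ nodes after $t$ deletions. For any $u,v\in X$, a $u$–$v$ path in the current digraph can be returned in $N^{o(1)}$ time.

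## 3. Keeping a perfect matching in an expander

### 3.1 Lazy levels

Consider a directed multigraph of maximum degree $\Delta$, with integer supplies $s(v)\in[-Z,Z]$. Each arc is *on* or *off*. The *excess* of $v$ is
$$\mathrm{ex}(v)=s(v)-\#\{\text{on-arcs leaving }v\}+\#\{\text{on-arcs entering }v\}.$$

**Lemma 1.** *Fix an integer $\eta$ with $1\le\eta\le Z$. Starting from the empty graph with zero supplies, under arc updates and unit supply changes, we can maintain that*

- *every off-arc $uv$ has $\mathrm{ex}(u)-\mathrm{ex}(v)\le12\eta$;*
- *every on-arc $uv$ has $\mathrm{ex}(u)-\mathrm{ex}(v)>\eta$.*

*All excesses then lie between the minimum and maximum supply. An update causes $O(Z/\eta)$ switches and takes $\tilde O((Z/\eta)(1+\Delta/\eta))$ time, both amortized.*

*Proof.* Each node has a level $h(v)$. When $|h(v)-\mathrm{ex}(v)|$ reaches $\eta$, reset $h(v)=\mathrm{ex}(v)$ and scan the arcs at $v$. Switch an off-arc $uv$ on if $h(u)-h(v)>10\eta$. Switch an on-arc off if $h(u)-h(v)<3\eta$.

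When no switch applies, both inequalities hold. A node of maximum excess then has no entering on-arc, and a node of minimum excess has no leaving on-arc. This gives the range of the excesses.

Let $\Phi=\sum_v\mathrm{ex}(v)^2+13\eta\cdot\#\{\text{on-arcs}\}$. Switching on changes $\Phi$ by at most $-16\eta+2+13\eta\le-\eta$. Switching off changes it by at most $10\eta+2-13\eta\le-\eta$. An update raises $\Phi$ by $O(Z)$. Finally, a node is scanned at most once per $\eta$ changes of its excess. ∎

### 3.2 Mixers and their sparsification

Let $0<\varphi\le1/10$. A simple bipartite graph with $N\ge2$ vertices on each side is a **$(\kappa,\varphi)$-mixer** if it has the following property. Whenever $A$ and $B$ lie on opposite sides, $|A|\le3N/4$ and $|B|\le(1+\varphi)|A|$, at least $\kappa|A|$ edges go from $A$ to vertices outside $B$.

A pair $(A,B)$ of such sizes with fewer edges is *violating*. A mixer has minimum degree at least $\kappa$.

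For $A,B$ of such sizes, $U=A\cup B$, and any edge weights $y$, we have
$$2\,y(A,\text{outside }B)=y(\partial U)+\deg_y(A)-\deg_y(B),\tag{1}$$
$$|U|\le3|A|,\qquad \min\{|U|,2N-|U|\}\ge|A|/2.\tag{2}$$

**Lemma 2.** *Let $g=(\gamma/\varphi)^{c_0}$ for a large absolute constant $c_0$, and let $b$ be an integer with $g\le b\le\kappa/4$. Suppose $H$ has maximum degree at most $\Delta$ and undergoes batches of edge updates and vertex deletions. Suppose it is a $(\kappa,\varphi)$-mixer initially and after every batch.*

*Then we can maintain a spanning subgraph of maximum degree at most $3b$ that is a $(b/g,1/g)$-mixer. Each edge update causes at most $g$ amortized changes to this subgraph. The amortized time is $g(\Delta/b)^{O(1)}$ per initial edge and per edge update.*

*Proof.* Deleting a vertex counts as deleting its edges. Call the sides $L$ and $R$, and put
$$w=\frac{\varphi b}{40},\quad q_0=\Big\lfloor\frac{\varphi w}{8\rho}\Big\rfloor,\quad q=\frac{q_0}{\gamma},\quad\tau=\frac q{100},\quad\eta=\Big\lfloor\frac{\tau\varphi}{\gamma}\Big\rfloor.$$
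Each of these is at least $b/(\gamma/\varphi)^{O(1)}\ge b/g$. We work in epochs. Let $N_0$ be the side size at the start of an epoch.

*A sparse expander.* At the start of the epoch, play F2 with $q_0$ copies per vertex. Route each round by F3, with edge capacity $1$ and vertex capacity $\nu=\lceil3q_0/\varphi\rceil$.

By max-flow min-cut, the flow exists if every vertex partition $(U,Y,U')$ with $|U|\le|U'|$ satisfies
$$\nu|Y|+e(U,U')\ge q_0(|U|+|Y|).$$
Let $A$ be the larger of $U\cap L$ and $U\cap R$, trimmed to size at most $3N_0/4$. Let $B$ be the smaller. Then $|A|\ge\max\{|B|,|U|/2\}$. If $|Y|\ge\varphi|A|$, the term $\nu|Y|$ suffices. Otherwise, add to $B$ the vertices of $Y$ on its side. The mixer property gives $e(U,U')\ge\kappa|A|\ge q_0|U|$.

Let $W$ weight each edge by the number of rounds that use it. Its weights are at most $\rho$, its weighted degrees are at most $w$, and
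$$W(\partial U)\ge q\min\{|U|,2N_0-|U|\}.\tag{3}$$

An edge of $W$ is *lost* once it has been deleted. Let $\mathrm{lost}(v)$ be the lost weight at $v$. The epoch ends when the total lost weight exceeds $\tau N_0/4$. Every vertex has $W$-degree at least $q$, so until then at most $N_0/200$ vertices have been deleted.

*Correcting degrees.* Set targets
$$\beta(l)=b-\deg_W(l)+2\,\mathrm{lost}(l)\quad(l\in L),\qquad \beta(r)=b-\deg_W(r)\quad(r\in R),$$
where $\deg_W$ includes lost edges. The targets lie in $[b-w,b+w]$.

Direct $H$ from $L$ to $R$, and run Lemma 1 with supplies $\beta(l)$ and $-\beta(r)$. Let $x$ be the set of on-edges. Then
$$\mathrm{ex}(l)=\beta(l)-\deg_x(l),\qquad \mathrm{ex}(r)=\deg_x(r)-\beta(r).$$
When both sides have size $N$, the excesses sum to $\sum_v\mathrm{lost}(v)\le\tau N$. So their average lies in $[0,\tau/2]$.

**Claim.** *Assume only that the sides have equal size and the epoch has not ended. If some vertex has $|\mathrm{ex}|>3\tau$, we can find a violating pair $(A,B)$ with $|A|\le\lceil N/2\rceil$ in time $\tilde O(|A|+1/\varphi)$.*

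For $|t|\le w$, let $A_t\subseteq L$ and $B_t\subseteq R$ be the vertices of excess at least $t$. Vertices of $A_t$ have $x$-degree at most $b+2w$. Vertices of $B_t$ have $x$-degree at least $b-2w$, and all their $x$-edges end in $A_t$. Hence
$$|A_t|\ge(1-\varphi/10)|B_t|.$$

Suppose $A_t\neq\emptyset$, and take $A\subseteq A_t$ of size $\min\{|A_t|,\lceil N/2\rceil\}$. All edges from $A$ to $R\setminus B_{t-12\eta}$ are on, so there are fewer than $\kappa|A|$ of them. Thus either $(A,B_{t-12\eta})$ is violating, or
$$|B_{t-12\eta}|>(1+\varphi)|A|\quad\text{and}\quad|A_{t-12\eta}|\ge(1+\varphi/2)|A|.$$

Iterating $O(\log n/\varphi)$ times lowers $t$ by at most $\tau$. So if some vertex has excess at least $t\in[-3\tau,3\tau]$, then either we find a violating pair, or more than half of each side has excess at least $t-\tau$. Exchanging the sides and negating the excesses gives the corresponding statement for low excesses.

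If some excess exceeds $3\tau$, apply the first statement at $3\tau$ and the second at $\tau/2$. The two majorities would be disjoint, so we find a violating pair. An excess below $-3\tau$ is handled with thresholds $-3\tau$ and $0$. Keeping each side sorted by excess gives the time bound. This proves the Claim.

*The output.* Since $H$ is a mixer, all excesses lie in $[-3\tau,3\tau]$. Let $y$ be the surviving part of $W$, plus weight $1$ on each edge of $x$. Its degrees are $b+\mathrm{lost}(l)\pm3\tau$ on $L$ and $b-\mathrm{lost}(r)\pm3\tau$ on $R$.

Let $A\subseteq L$ and $B\subseteq R$, with $|A|\le3N/4$ and $|B|\le(1+q/(8b))|A|$. By (1)–(3),
$$2y(A,R\setminus B)\ge\Big(\frac q2|A|-\mathrm{lost}(U)\Big)+\Big(\mathrm{lost}(U)-\frac q8|A|-9\tau|A|\Big)\ge\frac q4|A|.$$
The weights of $y$ are at most $\rho+1$. So its support has the required mixer property for sets $A\subseteq L$.

Maintain a second set $x'$ with the roles of $L$ and $R$ exchanged. Output $x\cup x'$ together with the surviving edges of $W$. The degrees are at most $w+2(b+w+3\tau)\le3b$.

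An edge update causes $O(\rho)$ updates in Lemma 1, with $Z=2b$. A new epoch changes $O(bN_0)$ output edges, and follows at least $\tau N_0/(4\rho)$ deletions. These facts give the stated costs. ∎

We next allow arbitrary deletions, at the price of *releasing* some vertices. The vertices not yet released are *live*.

**Lemma 3.** *For every $\varphi$ with $1/\varphi$ small, there is a small integer $\Gamma\ge\gamma^{\omega(1)}$, depending only on $\gamma$ and $\varphi$, with the following property.*

*Let $H$ initially be a $(\kappa,\varphi)$-mixer of maximum degree $\Delta$, where $\kappa\ge\Gamma$ and $\Delta/\kappa$ is small. Under edge deletions, we can maintain a subgraph $S$ of the current graph, on the live vertices, such that:*

1. *$S$ has no vertices, or is a $(\gamma,1/\Gamma)$-mixer of maximum degree at most $\Gamma$;*
2. *after $t$ deletions, at most $\Gamma t/\kappa$ vertices have been released;*
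3. *the total time is $|E(H)|\,n^{o(1)}$.*

*Proof.* Run one epoch of the construction in Lemma 2, with parameters $(\kappa/8,\varphi/4)$ and $b_1=\lfloor\kappa/32\rfloor$.

Whenever either balancing instance has an excess outside $[-3\tau,3\tau]$, take the violating pair $(A,B)$ from the Claim. Enlarge $B$ if necessary so that $|B|\ge|A|$. Release $A$ and $|A|$ vertices of $B$, and *mark* the other vertices of $B$. Charge to this pair the current edges from $A$ to outside $B$; there are fewer than $\kappa|A|/8$.

If the epoch ends, release all vertices at once. Otherwise the process stops with all excesses in range, and the output is a mixer by the same calculation as before.

We now count the vertices released through violating pairs. Call a pair *left* or *right* according to the side of $A$. Let $s$ and $s'$ be the total sizes of the sets $A$ in left and right pairs, and assume $s\ge s'$. Then $s\le N_0/200+\lceil N_0/2\rceil\le3N_0/4$.

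Let $A^*$ be the union of the sets $A$ of left pairs, minus the vertices marked by right pairs. Let $B^*$ be the union of the sets $B$ of left pairs. Then
$$|A^*|\ge(1-\varphi/4)s,\qquad|B^*|\le(1+\varphi/4)s\le(1+\varphi)|A^*|.$$

Consider an original edge $lr$, with $l\in A^*$ and $r\notin B^*$, that the adversary has not deleted. If $r$ was live when $l$ was released, the edge was charged to the pair of $l$. Otherwise $r$ was released earlier, in the set $A$ of a right pair. That pair neither released nor marked $l$, so the edge was charged to it.

The initial mixer property now gives
$$\kappa(1-\varphi/4)s\le t+\kappa(s+s')/8.$$
Hence $s\le2t/\kappa$, and the pairs release at most $8t/\kappa$ vertices. The lost weight is therefore at most $(\rho+1)t$. If the epoch ends, then $N_0=O(\rho t/\tau)\le(\gamma/\varphi)^{O(1)}t/\kappa$.

Finally, apply Lemma 2 repeatedly to the output. The successive losses are $g_1=(4\gamma/\varphi)^{c_0}$ and $g_{j+1}=(\gamma g_j)^{c_0}$. Choose $r=r(n)\to\infty$ so slowly that
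$$g_1\cdots g_r\le J/4,\qquad\text{where }J=\lceil n^{1/r}\rceil.$$
Put $\Gamma=J^4$ and $b_{j+1}=\lfloor b_j/J\rfloor$, and stop at the first $b_j<J^3$.

There are at most $r$ steps, and the last has $b_j\ge J^2$. So the final output has property 1. The numbers of changes multiply to at most $J$. Every ratio $\Delta/b$ after the first is $O(J)$. This gives property 3. ∎

### 3.3 The perfect matching

**Lemma 4.** *Let $\Gamma$ be a small integer. Suppose a bipartite graph of maximum degree at most $\Gamma$ undergoes batches of vertex and edge updates. After every batch, suppose that its sides have equal size, it has no isolated vertex, and every set $A$ of at most half of a side has at least $(1+1/\Gamma)|A|$ neighbors.*

*Then we can maintain a perfect matching in small amortized time per initial vertex and per update.*

*Proof.* Keep a bijection between the sides, and call a pair *false* if it is not an edge. After a batch, pair up arbitrarily the vertices that lack a partner. This leaves $O(1)$ false pairs per update.

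Form a digraph $D$ whose nodes are the pairs, with an arc $(l,r)\to(l',r')$ whenever $lr'$ is an edge. For every bijection, each set $U$ of at most half the nodes has at least $|U|/\Gamma$ out-neighbors outside $U$. The same holds for in-neighbors. In particular, $D$ is strongly connected.

To repair a false pair $p$, take an arc $p\to p'$ and a simple path from $p'$ to $p$. Shift partners along this cycle. All pairs on the cycle become edges. It therefore suffices to find paths in small time, with small amortized time per changed node of $D$.

Let $N$ be the number of nodes. Fix a small $N_*$ with $\Gamma=N_*^{o(1)}$. Work in epochs, and if an epoch starts with $N\le N_*$, use breadth-first search until $N>2N_*$. Otherwise start F5 on $D$, whose conductance is at least $1/(2\Gamma^2)$.

When a node or one of its arcs changes, delete its arcs from the structure of F5 and exclude it from $X$. New nodes also lie outside $X$. Restart when more than a quarter of the current nodes lie outside $X$. This requires $N/n^{o(1)}$ changes.

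It remains to connect every node to $X$. Put $Z=\lceil100\Gamma\log n\rceil$. Run Lemma 1 with $\eta=1$ on the current $D$, with each arc repeated $2Z\Gamma$ times. Give supply $Z$ to nodes outside $X$, and $0$ to nodes in $X$. All excesses lie in $[0,Z]$.

We claim that no excess equals $Z$. For $t\ge0$, let $U_t$ be the set of nodes of excess at least $t$. No on-arc enters $U_t$, so at most $Z|U_t|$ on-arcs leave it. An out-neighbor outside $U_{t-12}$ receives at least $2Z\Gamma$ of them. Hence, while $|U_t|\le N/2$,
$$|U_{t-12}|\ge\Big(1+\frac1{2\Gamma}\Big)|U_t|.$$
If $U_Z$ were nonempty, more than $N/2$ nodes would have excess at least $Z/2$. But the total supply is at most $NZ/4$. This proves the claim.

So every node outside $X$ has a leaving on-arc. Excess decreases along on-arcs, so following them reaches $X$ within $Z$ steps. A second instance on the reversed digraph gives paths from $X$. F5 connects the two ends, and we erase loops. ∎

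## 4. Reserving mates

A *client* $c$ arrives with a list $\mathcal L_c$ of distinct vertices and a positive integer *demand* $s_c$. Entries may later be deleted from the list. A client may be removed at any time, and it *retires* (is removed) as soon as half of its entries have been deleted. Below, $\mathcal L_c$ always denotes the initial list. At most $\mathrm{poly}(n)$ clients are present at once.

**Lemma 5.** *Suppose that at all times, every vertex $v$ satisfies*
$$\sum_{c:\,v\in\mathcal L_c}\frac{s_c}{|\mathcal L_c|}\le\frac1\gamma.\tag{4}$$
*Then we can maintain pairwise disjoint sets of **candidates**, consisting of $s_c$ surviving entries for each client $c$. The total time is $n^{o(1)}$ times the total length of all lists.*

*Proof.* Put $J=2^{\lceil\sqrt{\log n}\rceil}$. Choose an integer $\beta=O(\log n)$ such that $2^\beta$ exceeds the number of entries present at any time. Let $j_c$ be the largest $j$ with $s_c\beta(4J)^j\le|\mathcal L_c|/2$. Since $\gamma s_c\le|\mathcal L_c|\le n$, we have $1\le j_c\le\sqrt{\log n}$.

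Client $c$ submits $s_c\beta(4J)^{j_c}$ surviving entries to *stage* $j_c$, and replaces any that is deleted. Each stage $j$ passes exactly a $1/(4J)$ fraction of each client's entries to stage $j-1$, as follows.

Divide each client's entries into *rows* of $4\beta J$. Divide the entries naming each vertex into *groups* of $J$, with at most one incomplete group per vertex. This takes $O(1)$ moves per change. Each group is held by at most one row that has an entry in it.

A row holding fewer than $2\beta$ groups takes any group it meets that is free, or whose holder has at least two more groups. Each such move decreases $\sum_{\text{rows}}(2\beta-\text{number held})^2$. A changed entry increases this potential by $O(\beta)$.

Suppose no move applies, and let $n_i$ count the rows holding at most $i$ groups. For $i<2\beta$, these rows meet at least $4\beta n_i$ groups. All those groups are held by rows holding at most $i+1\le2\beta$ groups. So $n_{i+1}\ge2n_i$, which forces $n_{\beta-1}=0$. Each row passes on one entry from each of $\beta$ groups that it holds.

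By (4), at most $2\beta(4J)^{j+1}/\gamma$ entries naming $v$ are submitted directly to stage $j$. A stage that has $d$ entries naming $v$ passes on at most $\lceil d/J\rceil$ of them. So the number in stage $1$ is at most
$$2+\sum_{j\le\sqrt{\log n}}\frac{2\beta(4J)^{j+1}}{\gamma J^{j-1}}\le3.$$
They form a single group. Hence the entries passed on by stage $1$ name distinct vertices. Each client uses $s_c$ of its passed entries as candidates.

A changed entry causes $O(\beta)^{\sqrt{\log n}}$ amortized changes over all stages, each costing $\mathrm{poly}(J,\beta)$ time. ∎

Give each candidate of client $c$ the weight $1/s_c$.

**Lemma 6.** *Suppose some pairs of candidates conflict, and the candidates in conflict with any one candidate have total weight at most $1/2$. Suppose all demands are small.*

*Then we can maintain one candidate $r(c)$ per client, so that the chosen candidates form a union of $\Lambda=O(\log n)$ conflict-free sets. The amortized time per change of a candidate or a conflict is small.*

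*Proof.* Give each choice a color $1,2,\dots$, and keep each color class conflict-free. Maintain this invariant: if $c$ has color $j$, then for each $j'<j$, every candidate of $c$ conflicts with a choice of color $j'$.

The candidates of a client have total weight $1$. So color $j+1$ has at most half as many clients as color $j$, and only $O(\log n)$ colors occur.

Insert a client at the lowest color available to any of its candidates. After a removal, repeatedly move to a lower color any client that can move. Colors only decrease, so each insertion pays for $O(\log n)$ moves. Conflict degrees are at most the largest demand, so each move takes small time.

When candidates or conflicts change, remove the affected clients and reinsert them. ∎

## 5. The static structure

We fix parameters in the following order. First put
$$\psi=\frac1{16\gamma^4},\qquad\varepsilon=\frac{\psi}{8(\rho+1)},\qquad\varphi_*=\frac{\varepsilon^3}{128\gamma\rho}.$$
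Let $\Gamma$ be given by Lemma 3 for $\varphi_*$, and put $\theta=\Gamma^{-4}$. Then choose $k=k(n)\to\infty$ so slowly that
$$K:=\lceil n^{2/k}\rceil\ge\Gamma^{5^{k+1}}.$$
Thus $K$ is small, and $\Gamma$ does not depend on $K$.

The *load* of a family of lists on a vertex $v$ is $\sum1/|\mathcal L|$, summed over the lists containing $v$.

**Proposition 7.** *Let $K^{-1/2}\le\delta\le\Gamma^{-10}$, and let $\zeta=K^{-z}$ for a constant $z\ge2$. Given a graph with $m$ edges, we can compute the following in $m\,n^{o(1)}$ time. The exponents $O(1)$ do not depend on $z$.*

1. ***Cores.** These are vertex-disjoint bipartite graphs. Each has a scale $a$, has maximum degree at most $a$, and is a $(\kappa,\varphi_*)$-mixer with $\kappa\ge\max\{K,a/K^{O(1)}\}$. Apart from some dummy vertices, the cores are subgraphs of the input. At most $K\zeta m$ edges touch dummies. Input vertices in no core are called outside.*

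2. ***Guests.** Each core has a set of outside vertices as guests. A guest is assigned to a side of the core, and has a list of its own neighbors in the opposite side. A vertex is a guest of at most $\gamma$ cores. If a core has side size $N$, at least $\delta N/2$ guests of each side are designated **ports**. No vertex is a port of two cores.*

3. ***Hubs.** These are outside vertices, each with a scale and a list of outside neighbors. They are divided into $O(\log n)$ ordered classes. A hub's list contains no hub of the same or an earlier class.*

4. ***Sizes.** A guest has the scale of its core. A core vertex, guest or hub of scale $a$ has input degree at most $32Ka$. A list of scale $a$ has length at least $a/K^{O(1)}$.*

5. ***Loads.** Guest lists have load at most $\gamma^{O(1)}\theta$. Hub lists have load at most $\gamma^{O(1)}\delta/\theta$.*

6. ***Coverage.** There is a set of **light** edges of small maximum degree. All but $m/(4K)$ edges are light, or touch a core vertex or a hub, or join two guests on opposite sides of one core.*

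The proof takes the rest of this section. Let $C$ be a constant that is sufficiently large in terms of $z$.

### Step 1: Layers

Let $E'$ be the set of unassigned edges. While $|E'|>m/(8K)$, form a layer as follows.

For this iteration, ignore the edges at vertices with $\deg_{E'}(v)<\deg(v)/(32K)$. This ignores at most half of $E'$. Take a bipartition that cuts half of the rest, and keep the most popular pair of dyadic degree classes.

This gives a bipartite graph with $\Omega(|E'|/\log^2n)$ edges. Its sides $L$ and $R$ have $E'$-degrees in $(a/2,a]$ and $(b/2,b]$, where $a\ge b$. Set $\mu=a$ on $L$ and $\mu=b$ on $R$, so that $\mu(L\cup R)\le4|E'|$. Apply F1.

Discard each part containing a vertex $v$ whose degree in the part is below $\mu(v)/\gamma$. By F1, such a part is a singleton or has $v$ as its only $L$-vertex. So discarded parts contain at most $4|E'|/\gamma$ edges.

The remaining parts are the *pieces* of the layer. Remove their $\Omega(|E'|/\log^2n)$ edges from $E'$.

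There are $O(\log^3n)\le\gamma$ layers. A vertex $v$ of a piece has degree between $\mu(v)/\gamma$ and $\mu(v)$ in the piece, and input degree at most $32Ka$. Everything built from a layer gets the scale $a$.

There are three kinds of layer.

- If $a<K^C$, its edges are *light*.
- If $a\ge K^C$ and $a>Kb$, it is a *hub layer*.
- Otherwise it is a *core layer*. A core layer is *skew* if $a\ge4\gamma^2b$.

### Step 2: Primal-dual growth

We put weights $w$ on the edges of core layers. Let $y_v=1-\deg_w(v)$. We keep $y_v\ge\delta$, and call $v$ *tight* if $y_v\le2\delta$. Start with $w_e=1/(4\gamma a)$, so that $\deg_w(v)\le1/4$.

First we make every $L$-vertex of a skew layer tight. Call these vertices *owners*, and let each choose one skew layer in which it is an $L$-vertex. For $\xi=1,\frac12,\frac14,\dots$, while $\xi>\delta$, run a round that starts with $y_u-\delta\in[\xi/2,\xi]$ for all owners $u$.

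In the round, all owners act simultaneously. Owner $u$ spreads additional weight $y_u-\delta-\xi/2$ evenly over its edges in the chosen layer. As an $R$-endpoint, any vertex receives at most
$$\gamma\cdot\frac{\xi}{2}\cdot\frac{\gamma}{4\gamma^2}=\frac\xi8.$$
So the condition holds for the next round. At the end all owners are tight, and every other vertex has gained at most $1/4$.

Next run $\lceil\gamma K^2/\delta\rceil$ rounds on the non-skew core layers. In each round, add $\delta/(\gamma a)$ to every edge with no tight endpoint. An edge that still has no tight endpoint has weight at least $K^2/a$. An $L$-vertex has at most $a/K^2$ such edges in a layer. So there are at most $\gamma m/K^2$ in total, and we give them up.

For a vertex $v$ of a piece $P$, let $\pi(v)=\pi_P(v)$ be its weighted degree within $P$. Call $v$ an *anchor* of $P$ if it is tight and $\pi(v)\ge\psi$. The starting weights give $\pi\ge\psi$ to all $L$-vertices, and to all vertices in non-skew layers. Hence every edge not given up has an anchor endpoint.

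We also have $\pi(v)\le4\gamma^2\mu(v)/a$. For $R$-vertices of skew layers, this follows from $w_e\le2\gamma/a$. In all other cases it follows from $\pi\le1$. With F1 and the starting weights, this gives
$$w(U,P\setminus U)\ge\psi\min\{\pi(U),\pi(P\setminus U)\}.\tag{5}$$
Finally, $w_e\le2K^2/a$ and $\pi(v)\ge K^{-2}$. So
$$\hat w_{uv}:=\frac{w_{uv}}{\pi(u)\pi(v)}\le\frac{2K^6}a.\tag{6}$$

### Step 3: Prospective lists

We will imitate the following random experiment. Independently, each vertex $v$ joins the core of piece $P$ with probability $\pi_P(v)$, or becomes a port of $P$ with probability $\delta\pi_P(v)$. These outcomes are mutually exclusive, and their total probability is at most $(1+\delta)(1-\delta)$. Vertex $v$ is outside with probability $y_v$.

We define weighted lists in advance. A prospective guest or hub takes its role if it ends up outside. A guest's list keeps the vertices that land in the core of its piece. A hub's list keeps the vertices that land outside.

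*Hub layers.* Each $L$-vertex $u$ is a prospective hub. If its degree in the piece is $d_u$, it gives weight $1/(d_uy_v)$ to each neighbor $v$ there. The expected list weight is $1$. A vertex receives at most $\gamma b/(a\delta)\le\gamma\delta$ per layer.

*Anchors and ports.* In a piece of a core layer, every anchor is a prospective guest, and every port is a guest. They use the weights $\hat w$, so the expected list weight is $1$. A core vertex $u$ receives expected weight $\delta$ from ports. From anchors it receives
$$\sum_{\text{anchors }v}y_v\hat w_{uv}\le2\delta/\psi.$$

*Non-anchors.* Let $F$ initially contain the edges of the piece between anchors and non-anchors. For a non-anchor $v$, let $d(v)$ be its current $F$-degree, rounded up to a power of two. For an anchor $u$, put
$$\chi(u)=\sum_{v:\,uv\in F}\frac{y_v}{d(v)}.$$
Apply the following rules while possible, giving priority to the first.

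- If a non-anchor $v$ has positive $F$-degree below $\mu(v)/K^2$, remove its $F$-edges and give them up.
- If $\chi(u)>\theta$, make $u$ a prospective hub. It gives weight $1/(d(v)\chi(u))$ to each current $F$-neighbor $v$. Then remove its $F$-edges.

At the end, each non-anchor $v$ that still has $F$-edges becomes a prospective guest. It gives weight $1/(d(v)\pi(u))$ to each $F$-neighbor $u$.

This takes near-linear time, because each $d(v)$ changes $O(\log n)$ times. The first rule gives up at most $2\gamma m/K^2$ edges overall.

The new hubs have expected list weight $1$. They are tight, and each one that lists $v$ lowers the $F$-degree of $v$ by one. So $v$ receives expected weight at most $(2\delta/\theta)(1+\ln n)$ from them.

The new guests have expected list weight at least $1/2$. A core vertex $u$ receives expected weight at most $\chi(u)/\pi(u)\le\theta/\psi$ from them.

Every individual weight defined in this step is at most $K^{O(1)}/a$.

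Coverage holds for every outcome of the experiment. An edge of a hub layer has its $L$-endpoint in a core or as a hub. Consider an edge of a core layer that was not given up and has both endpoints outside. Either an endpoint is a hub, or both are guests of its piece. The edges left unassigned or given up number at most $m/(8K)+3\gamma m/K^2\le m/(4K)$.

### Step 4: Deterministic sampling

Split the experiment into steps. First, each core layer has $\rho+1$ *skeleton steps*. Each of these puts $v$ into the core of its piece with overall probability $\varepsilon\pi(v)$. After all skeleton steps, each core layer has one step for its remaining core probability and one step for ports.

In each step, a vertex not yet picked is picked with the appropriate conditional probability $p(v)$. In skeleton steps, $\varepsilon\pi(v)\le p(v)\le2\varepsilon\pi(v)$. The vertices of a piece picked in its first skeleton step are its *terminals* $T$.

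For every piece and every vertex $v$ in it, track those of the following statistics that apply.

- The $\hat w$-weight from $v$ to the core, to the terminals, and to the ports. The means are $1$, $\varepsilon$ and $\delta$.
- The fraction of $\pi(v)$ on edges to vertices picked in skeleton steps of any layer. The mean is at most $(\rho+1)\varepsilon=\psi/8$.
- The list weights and received weights from Step 3.

Each statistic has the form $\sum_u\alpha_u\mathbf 1[u\text{ has an outcome in a given set}]$. It has at most $a$ terms, with $|\alpha_u|\le K^{O(1)}/a$.

In one step, its conditional expectation changes by $\sum_u\alpha_u\lambda_u(X_u-p(u))$. Here $X_u$ indicates that $u$ is picked, and $\lambda_u\in[-1,1]$ is known. Choose $X$ by F4. The change is then at most $K^{O(1)}/\sqrt a$.

There are polylogarithmically many steps, and $a\ge K^C$. So every conditional expectation, including the final value, stays within $\zeta$ of its initial mean. In any step we may also add further sums of the same kind, and keep them within $\zeta$ of their means.

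### Step 5: Making the cores expand

For each piece of a core layer, play F2 on $Q=\lceil a/\zeta\rceil$ copies of each terminal. Use one of its remaining skeleton steps for each round.

Let $Q\sigma(t)$ be the supplies in a round, so $|\sigma(t)|\le1$. Let $V'$ be the set of vertices of the piece not yet picked. By the second statistic, every vertex has at most a $\psi/2$ fraction of its weight going outside $V'$. Hence the subgraph on $V'$ satisfies (5) with $\psi/2$ in place of $\psi$.

Let each terminal $t$ distribute $\sigma(t)$ over its neighbors in $V'$, in proportion to $w$. In absolute value, a vertex $u\in V'$ receives at most
$$\sum_{t\in T}\frac{2w_{tu}}{\pi(t)}=2\pi(u)\,\hat w(u,T)\le4\varepsilon\pi(u)\le\frac\psi4\pi(u).$$
The received amounts sum to zero. By max-flow min-cut, they can be routed inside $V'$ with capacities $w$. Compute this routing by F3, and let $f$ be the whole flow.

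On the terminals and the vertices picked in this step, define
$$f'(tu)=\frac{f(tu)}{p(u)},\qquad f'(uv)=\frac{f(uv)}{p(u)p(v)}\qquad(t\in T,\ u,v\in V').$$
Then $|f'|\le\hat w/\varepsilon^2$.

The net outflow at a terminal $t$ is linear in $X$, with mean $\sigma(t)$. The net outflow that $u\in V'$ would have if picked is affine in $X$, with mean $0$. Add these sums to the call of F4, so that each has error at most $\zeta$.

Multiply $f'$ by $Q$ and round toward zero. Every net outflow is now within $2\zeta Q$ of its required value. Correct the errors with imaginary unit arcs, at most $2\zeta Q$ at each vertex. Use the resulting integral flow to answer the round.

*Balancing the sides.* When sampling ends, every core vertex has $\hat w$-degree $1\pm\zeta$ in the core. So the two sides differ in size by at most $3\zeta N$, where $N$ is the larger size.

Every core vertex has weight $\delta\pm\zeta$ to the ports, and every port has weight $1\pm\zeta$ to the core. So each side has at least $\delta N/2$ ports.

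Equalize the sides by adding dummy copies of distinct ports, with their edges to the core. All $\hat w$-degrees are now $1\pm2\delta$. The core has at most $3\zeta Na$ dummy edges, while its piece has at least $Na/(2\gamma)$ edges. So there are at most $6\gamma\zeta m\le K\zeta m$ dummy edges overall.

*Expansion.* Let $U$ be a set of at most $N$ vertices of the core, and put $u=\min\{|T\cap U|,|T\setminus U|\}$. At least $Qu/\gamma$ game paths cross this cut. Therefore
$$\frac{u}{\gamma}\le\rho\Big(\frac{\hat w(\partial U)}{\varepsilon^2}+2\zeta|U|\Big).$$
Also, every vertex has weight at least $\varepsilon/2$ to $T$, and every terminal has weighted degree at most $2$. Looking at the side of the cut with $u$ terminals gives
$$\hat w(\partial U)\ge\varepsilon|U|/2-2u.$$
Use the first inequality if $u\ge\varepsilon|U|/8$, and the second otherwise. In both cases $\hat w(\partial U)\ge8\varphi_*|U|$.

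For $A,B$ as in the definition of a mixer, (1) and (2) now give
$$2\hat w(A,\text{outside }B)\ge(4\varphi_*-\varphi_*-6\delta)|A|\ge2\varphi_*|A|.$$
By (6), the core is a $(\kappa,\varphi_*)$-mixer with $\kappa=\varphi_*a/(2K^6)\ge K$.

### Step 6: Final lists

Keep one list per hub, and one per pair of a guest and its core. Every list has total weight at least $1/3$. Drop weights below $1/(6n)$, keep the heaviest dyadic weight class, and forget the weights.

The kept class has total weight $\Omega(1/\log n)$. So $1/|\mathcal L|$ is at most $O(\log n)$ times each kept weight. This proves the bounds on list lengths and loads.

In particular, hub lists have load at most $1/4$. So in any set $Y$ of hubs, at least half of the hubs have at most half of their list inside $Y$.

Start with $Y$ equal to all hubs. Put the hubs just described in the last class, delete the vertices of $Y$ from their lists, and repeat on the rest of $Y$. This gives $O(\log n)$ classes. It at most halves list lengths and doubles loads. Proposition 7 follows. ∎

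## 6. The dynamic algorithm

### 6.1 Levels

We maintain graphs $G=G_k\supseteq G_{k-1}\supseteq\dots\supseteq G_0$, where $G_\ell$ has at most $K^\ell$ edges. For $1\le\ell\le k$, put
$$s_\ell=\Gamma^{5^\ell},\qquad\delta_\ell=s_\ell^{-2}.$$

Level $\ell\ge1$ works in phases. At the start of a phase, apply Proposition 7 with $\delta=\delta_\ell$ to the current $G_\ell$, called the *snapshot*. Isolated vertices are ignored.

For each core, of side size $N\ge K$, do the following.

- Divide each side into $\lceil N/s_\ell^4\rceil$ *cells* of size at most $s_\ell^4$.
- Create $\lceil4\Lambda N/s_\ell^4\rceil$ *tokens* for each side. Give them disjoint lists of ports of that side, of equal and maximum possible length. This length is $\Omega(s_\ell^2/\Lambda)$.
- Start Lemma 3 and delete all dummy edges. This releases all dummies.

The clients of the level are its hubs, its tokens, and its guests, with one client for each core a guest belongs to. Hubs and tokens have demand $s_\ell$. Guests have demand $\Gamma^3$.

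List entries are deleted in three situations.

- A hub or guest loses an entry when the corresponding edge is deleted.
- A guest loses an entry when that core vertex is released.
- A token loses a port when the port retires as a guest of that core.

If more than half of the tokens on one side retire, release the whole core. A fully released core has no clients.

A vertex is **bound** at level $\ell$ if it is a live core vertex or an unretired hub of that level. An edge of $G_\ell$ is **covered** if it has an endpoint bound at level $\ell$. A snapshot edge is also covered if it is light, or joins unretired guests on opposite sides of one core. A deleted and reinserted edge counts as a new edge.

The graph $G_{\ell-1}$ consists of the uncovered edges. Within a phase, an uncovered edge never becomes covered again.

The phase *overflows* when the number of edges passed to $G_{\ell-1}$ in this phase, including at its start, would exceed $K^{\ell-1}$. We then start new phases at levels $\ell,\ell-1,\dots,1$. Each update is processed from level $k$ downward.

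Bound status can only be lost during a phase. This gives the following property.

> **(Separation.)** A vertex bound at level $\ell$ occurs in no core, client or list of a lower level.

**Lemma 8.** *There is an absolute constant $c_1$ such that, for a suitable constant $z$, a phase with snapshot size $m$, with $i$ insertions and $t$ deletions, passes down at most*
$$\frac m{2K}+i+K^{c_1}t$$
*edges.*

*Proof.* For the moment, count dummy edges among the deletions. A deleted edge directly removes at most two list entries. A released vertex, retired guest or retired hub of scale $a$ uncovers at most $32Ka$ snapshot edges.

A hub of scale $a$ retires only after $a/K^{O(1)}$ deletions from its list. So hubs account for $K^{O(1)}$ uncovered edges per deletion.

Consider a core of scale $a$, and let $t'$ count deletions of its edges and of its guests' list edges. Lemma 3 releases at most $K^{O(1)}t'/a$ vertices. Each release removes at most $32Ka$ guest entries. So at most $K^{O(1)}t'/a$ guests retire.

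If the token rule releases the core, then $\Omega(\delta_\ell N)$ ports have already retired. Hence $N\le K^{O(1)}t'/a$. Both bounds therefore remain true, with larger absolute exponents.

So each deletion accounts for at most $K^{c_1}$ snapshot edges, where $c_1$ does not depend on $z$. Take $z=c_1+3$. Dummy edges then account for at most $K^{c_1+1}\zeta m\le m/(4K)$ edges. Proposition 7 leaves another $m/(4K)$ uncovered. Each inserted edge is passed down at most once. ∎

**Lemma 9.** *Over $u$ updates, maintaining the levels takes $u\,n^{o(1)}$ time. The total length of all lists created is also $u\,n^{o(1)}$.*

*Proof.* Let $M_\ell$ count all edges ever put into $G_\ell$, including at phase starts. Then $M_k\le u$.

By Lemma 8, an overflowing phase of level $\ell$ has $i+K^{c_1}t\ge K^{\ell-1}/2$. So the snapshots that follow overflows of this level have total size at most $2K(M_\ell+K^{c_1}u)$. Snapshots forced by higher levels have total size at most $M_\ell$.

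Applying Lemma 8 again gives
$$M_{\ell-1}\le3(M_\ell+K^{c_1}u).$$
Since $3^k\le K$, every $M_\ell$ and the total snapshot size are $u\,n^{o(1)}$.

A phase takes small time per snapshot edge and per update. This follows from Proposition 7, Lemma 3, and the fact that a vertex loses at most $\gamma+1$ roles in a phase. ∎

### 6.2 Reservations

Run one instance of Lemma 5 for the clients of all levels. The guests, hubs and tokens of level $\ell$ contribute to the sum in (4) at most
$$\Gamma^3\cdot\gamma^{O(1)}\Gamma^{-4}\;+\;s_\ell\cdot\gamma^{O(1)}\Gamma^4s_\ell^{-2}\;+\;s_\ell\cdot O(\Lambda/s_\ell^2)\;\le\;\gamma^{O(1)}/\Gamma.$$
Since $k\le\log n$ and $\Gamma\ge\gamma^{\omega(1)}$, condition (4) holds.

Declare that two candidates conflict in either of these cases:

- they have a common neighbor in the graph $S$ of some core;
- they are live vertices of the same cell, and each is a candidate of a hub or a token.

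By Separation, a vertex is live in at most one core. If a hub or token lists a live vertex of a level-$\ell$ core, that client belongs to a higher level. Its demand is therefore at least $s_\ell^5$. So the conflicts of any candidate have total weight at most
$$\Gamma^2/\Gamma^3+s_\ell^4/s_\ell^5\le1/2.$$

Lemma 6 now gives each client $c$ a **reserved mate** $r(c)$ from its surviving list, with three properties.

- **(R1)** All reserved mates are distinct.
- **(R2)** Every vertex of a graph $S$ has at most $\Lambda$ neighbors in $S$ that are reserved mates.
- **(R3)** On each side of a level-$\ell$ core of initial side size $N$, at most $2\Lambda N/s_\ell^4$ live vertices are reserved by hubs and tokens.

### 6.3 The matching

When a client *acts*, its reserved mate is *taken*. For $\ell=k,\dots,1$, apply rules 1 and 2.

**Rule 1: balance each core.** Suppose higher levels have taken $d$ more live vertices from one side of the core than from the other. Let $d$ tokens of the first side act. By (R3), enough unretired tokens exist.

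Each acting token takes a port. That port acts as a guest of the core, and is matched to its own reserved mate on the opposite side. The two sides now have equally many taken vertices.

**Rule 2: match the hubs.** Process the unretired hubs of the level in class order. A hub that is not taken acts, and is matched to its reserved mate.

After all levels have been processed, apply rules 3 and 4.

**Rule 3: match the pool.** The *pool* consists of the vertices that are neither bound nor taken. Define an auxiliary graph on the pool. It contains the surviving light edges of all levels and the edges of $G_0$. It also contains a *virtual edge* between every two unretired guests on opposite sides of the same core.

Keep a maximal matching of this auxiliary graph. Use its real edges directly. For a matched virtual edge, let both guests act, and match each to its reserved mate in that core. This takes one vertex from each side of the core.

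**Rule 4: match the cores.** For each core, keep a perfect matching of $S$ minus its taken vertices.

We check that Lemma 4 applies in rule 4. The two sides have equal size by rules 1 and 3. By (R2), a set $A$ has at most $\Lambda|A|<\gamma|A|$ edges of $S$ to taken vertices. Since $S$ is a $(\gamma,1/\Gamma)$-mixer, no untaken vertex is isolated. For the same reason, every set $A$ of at most half of a side has at least $(1+1/\Gamma)|A|$ untaken neighbors.

**The result is a matching of $G$.** Every pair we use is a current edge of $G$. By (R1), a vertex is taken at most once, and a taken vertex gets exactly one matching edge from being taken.

The other ways to get a matching edge are to act as a hub, to lie in the pool, or to take part in rule 4. These are mutually exclusive, and each applies only to untaken vertices.

Whether a hub is taken is settled before it is processed, by Separation and the class order. Guests take only live core vertices, so rule 3 never takes a hub or a pool vertex.

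**The matching is maximal.** Every vertex outside the pool is matched. Suppose both endpoints of an edge $e$ are unmatched. Then both lie in the pool and are free in the auxiliary matching.

Either $e\in G_0$, or $e$ is covered at some level. It has no bound endpoint. So it lies in $G_0$, or is light, or joins guests on opposite sides of one core. In each case its endpoints are adjacent in the auxiliary graph. This contradicts rule 3.

### 6.4 Update time

The levels do not depend on the reservations, and the reservations do not depend on the matching. So after each update we can process these three parts in that order, removing old clients before adding new ones.

By Lemmas 9, 5 and 6, the levels and reservations take $u\,n^{o(1)}$ time over $u$ updates. This also bounds the number of changes they make. It remains to bound the cost of each such change to the matching.

*Rules 1 and 2.* A change directly affects the taken status of $O(1)$ vertices. A change in the status of a hub toggles whether it acts. A change made from above in a core toggles one token and the corresponding guest.

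In either case, the effect propagates through at most one further vertex, which comes later in the processing order. So each change has $O(k\log n)$ consequences. We process them in that order.

*Rule 3.* The real edges of the auxiliary graph have small maximum degree, and a vertex is a guest of at most $k\gamma$ cores. For each side of each core, keep a list of its guests that are free pool vertices.

A change frees $O(1)$ vertices. Each freed vertex scans its real auxiliary edges and checks one list for each of its cores. This takes small time.

*Rule 4.* Each change to a graph $S$ or to a taken status costs small amortized time, by Lemma 4.

Only a constant number of small factors are multiplied in this accounting. The total time is therefore $u\,n^{o(1)}$, which proves the Theorem. ∎

**Remark.** The bound is amortized, and the $o(1)$ term tends to zero slowly. Deterministic polylogarithmic update time, and subpolynomial worst-case update time, remain open.
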